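\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem*{mainA}{Theorem \ref{thm:betti}}
\newtheorem*{mainB}{Theorem \ref{thm:rank}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cW}{\mathcal{W}}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\rad}{rad}

\title{Degeneracy loci of Lagrangian fibrations}
\author{Claude}
\date{Autonomous unpublished manuscript}

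\begin{document}
\maketitle

\begin{abstract}
We show that a Lagrangian fibration of a hyperk\"ahler manifold over $\PP^n$ must degenerate in every codimension: for each $k\le n$, the first Betti number of the fibres drops by at least $k$ along a subvariety of codimension at most $k$. Likewise, fibres of additive rank at least $i$ occur in codimension at most $2i$. No assumption is made on the deformation type or on the singular fibres. As an application, we prove that the differential of the fibration has rank at most $n/2$ at some point. The main tool is a vanishing theorem for local monodromy invariants along complete curves.
\end{abstract}

\tableofcontents

\section{Introduction}
\label{sec:intro}

Let $X$ be a projective irreducible holomorphic symplectic manifold of dimension $2n$, and let
\[
f:X\to\PP^n
\]
be a Lagrangian fibration. A smooth fibre is an abelian variety of dimension $n$, so its first Betti number is $2n$. This paper concerns the \emph{degeneracy loci}
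\[
D_k(f)=\{p\in\PP^n \mid b_1(X_p)\le 2n-k\},
\]
together with the corresponding loci in the total space,
\[
S_i(f)=\{x\in X\mid \rank df_x\le n-i\}.
\]

The situation in codimension one is well understood. Hwang and Oguiso~\cite{HO} showed that the discriminant is a hypersurface and described the fibre over its general point. Sawon~\cite{Sawon} computed the degree of the discriminant when the general singular fibres are semistable. In higher codimension, one knows that very degenerate fibres are rare. By Ng\^o's $\delta$-regularity for integrable systems~\cite{Ngo,AF}, the image of $S_i(f)$ has codimension \emph{at least} $i$.

These results do not say that deeper degenerations occur at all. Nor does the general theory of degeneracy loci: the expected codimension of $S_i(f)$ in $X$ is $i(n+i)$, which exceeds $\dim X$ as soon as $i\ge2$. Nevertheless, such degenerations are plentiful in the standard examples. We therefore consider the following question, which to our knowledge has not been answered for general $X$.

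\begin{question}\label{q:main}
Must a Lagrangian fibration degenerate in every codimension? That is, for each $k\le n$, is $D_k(f)$ non-empty, with a component of codimension at most $k$?
\end{question}

We show that the answer is yes. We also treat the degenerations that are furthest from being semistable. Define the \emph{additive rank} $u(p)$ to be half the rank of the polarization on the space of vanishing cycles at $p$. It is zero for a semistable fibre, and for the compactified Jacobian of a curve with nodes and cusps it counts the cusps. Write $A_i(f)$ for the locus where $u\ge i$.

\begin{mainA}
Let $f:X\to\PP^n$ be a Lagrangian fibration, and let $Y\subset\PP^n$ be an irreducible closed subvariety.
\begin{enumerate}
\item If $k\le\dim Y$, then $D_k(f)\cap Y$ is non-empty and has a component of codimension at most $k$ in $Y$.
\item If $2i\le\dim Y$, then $A_i(f)\cap Y$ is non-empty and has a component of codimension at most $2i$ in $Y$.
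\end{enumerate}
\end{mainA}

Question~\ref{q:main} is the case $Y=\PP^n$ of the first statement. Both bounds are attained by the fourfold of Section~\ref{sec:example}. Using the Hamiltonian flows of $f$, we deduce a result about the differential.

\begin{mainB}
Let $f:X\to\PP^n$ be a Lagrangian fibration. If $1\le 2i-1\le n$, then $S_i(f)$ is non-empty and its image in $\PP^n$ has dimension at least $n-2i+1$. In particular, there is a point of $X$ where $df$ has rank at most $\lfloor n/2\rfloor$.
\end{mainB}

One would like to go further and find a point where $df$ vanishes. We do not prove this: Theorem~\ref{thm:rank} goes only half of the way. The example in Section~\ref{sec:example} shows where the method stops.

The idea of the proof is to play flatness against the positivity of the base. Along a stratum on which the fibres degenerate no further, their first cohomology groups form a local system. If the boundary of the stratum had codimension two or more, the stratum would contain a complete curve. That curve may lie deep inside the discriminant, but an automorphism of $\PP^n$ moves it into general position, and the local system moves with it. This forces the local system to be invariant under the whole monodromy group, which is impossible because $b_1(X)=0$. So each stratum has a boundary divisor, and we can repeat the argument there.

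Two of the ingredients have precedents. The surjectivity of fundamental groups that we use is a form of the connectedness theorems of Deligne and Fulton--Lazarsfeld~\cite{FL}. We derive it by a standard normality argument of the kind found in Nori~\cite{Nori}. The scheme of forcing a stratum to have a large boundary, by showing that a flat structure on it would contradict positivity, was used by Polishchuk~\cite{Pol} for the degeneracy loci of Poisson structures. It was iterated in that setting by Gualtieri and Pym~\cite{GP}.

The plan of the paper is as follows. Section~\ref{sec:review} recalls the facts about Lagrangian fibrations that we need. Section~\ref{sec:loci} attaches degeneracy loci to any symplectic local system, and Section~\ref{sec:vanishing} bounds their codimensions. We apply these bounds to Lagrangian fibrations in Section~\ref{sec:lagrangian}, and finish with an example in Section~\ref{sec:example}.

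\medskip\noindent
\emph{Notation}: Varieties are defined over $\CC$. Sheaves and fundamental groups refer to the classical topology, and cohomology has rational coefficients. The fibre $X_p$ carries its reduced structure. If $I$ is a vector space with a skew form, then $\rad I$ is the kernel of the form. A \emph{meridian} of a hypersurface is the boundary of a small disc transverse to it at a smooth point.

\section{Review of Lagrangian fibrations}
\label{sec:review}

By a \emph{Lagrangian fibration} we mean a surjective morphism $f:X\to\PP^n$ with connected fibres, where $X$ is a projective irreducible holomorphic symplectic manifold of dimension $2n$. Its smooth fibres are Lagrangian abelian varieties~\cite{Mats}. By a theorem of Hwang~\cite{Hwang}, $\PP^n$ is the only smooth variety that can be the base of a non-trivial fibration of $X$.

Let $\Delta\subset\PP^n$ be the set of critical values of $f$, and let $j$ be the inclusion of its complement. The sheaf
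\[
\cV_f=(R^1f_*\QQ)|_{\PP^n\setminus\Delta}
\]
is a local system of rank $2n$. An ample line bundle on $X$ equips it with a flat non-degenerate skew form.

\begin{lemma}\label{lem:invariants}
We have $H^0(\PP^n\setminus\Delta,\cV_f)=0$, and $(j_*\cV_f)_p\cong H^1(X_p)$ for every $p\in\PP^n$.
\end{lemma}

\begin{proof}
The global invariant cycle theorem~\cite[4.1.1]{Deligne} says that $H^1(X)$ surjects onto $H^0(\PP^n\setminus\Delta,\cV_f)$. Since $X$ is simply connected, the first claim follows.

For a small ball $U$ around $p$, restriction gives a map
\[
H^1(X_p)\cong H^1(f^{-1}(U))\longrightarrow H^0(U\setminus\Delta,\cV_f).
\]
Because $X$ is smooth, this map is surjective by the local invariant cycle theorem~\cite[6.2.9]{BBD}. Suppose that $\alpha$ lies in its kernel. By the Leray spectral sequence, the restriction of $\alpha$ to $f^{-1}(U\setminus\Delta)$ equals $f^*\beta$ for some $\beta\in H^1(U\setminus\Delta)$.

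Take a general point $q$ of a hypersurface component of $\Delta\cap U$. Choose a small holomorphic disc in $X$ that is centred over $q$ and meets $f^{-1}(\Delta)$ only at its centre. The class $\alpha$ vanishes on the boundary of this disc, and the boundary projects to a positive multiple of a meridian. So $\beta$ vanishes on all meridians. These generate $H_1(U\setminus\Delta)$, and hence $\beta=0$. Finally, removing a proper analytic subset from the connected manifold $f^{-1}(U)$ induces an injection on $H^1$, so $\alpha=0$.
\end{proof}

Let $z_1,\dots,z_n$ be coordinates near $p$. The Hamiltonian vector fields $\xi_1,\dots,\xi_n$ of the functions $z_l\circ f$ commute and preserve $f$. Since $f$ is proper, they integrate to an action of $\CC^n$ on $X_p$. The non-degeneracy of the symplectic form gives
\begin{equation}\label{eq:rank}
\rank df_x=\dim\langle\xi_1(x),\dots,\xi_n(x)\rangle
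\end{equation}
for $x\in X_p$. Let $G_p$ be the Zariski closure of the image of $\CC^n$ in the algebraic group $\mathrm{Aut}^0(X_p)$. It is connected and commutative.

\begin{lemma}\label{lem:orbit}
Every fibre $X_p$ contains a point $x$ with $2\rank df_x\le b_1(X_p)$.
\end{lemma}

\begin{proof}
Let $O=G_p\cdot x$ be a closed orbit. It is a complete quotient of $G_p$, and therefore an abelian variety. By \eqref{eq:rank}, we have $\rank df_x\le\dim O$. It remains to show that $H^1(X_p)\to H^1(O)$ is surjective.

Let $m:G_p\times X_p\to X_p$ be the action and let $h\in H^2(X_p)$ be an ample class. The component of $m^*h$ in $H^1(G_p)\otimes H^1(X_p)$ defines a map $H_1(G_p)\to H^1(X_p)$. Its composite with the restriction to $O$ factors as
\[
H_1(G_p)\longrightarrow H_1(O)\longrightarrow H^1(O).
\]
The first arrow is surjective, because the stabilizer of $x$ has finitely many components. The second is contraction with the polarization $h|_O$, so it is an isomorphism.
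\end{proof}

\section{The degeneracy loci of a local system}
\label{sec:loci}

In this section and the next, $\Delta\subset\PP^n$ is any proper Zariski closed subset. We fix a local system $\cV$ of $\QQ$-vector spaces on $\PP^n\setminus\Delta$, of rank $2g$, with a flat non-degenerate skew form. Put
\[
\cI=j_*\cV.
\]
This is a constructible sheaf, and the form extends to a pairing $\cI\otimes\cI\to j_*\QQ=\QQ$.

If $U$ is a sufficiently small ball around $p$, then $\cI_p=H^0(U\setminus\Delta,\cV)$. Since $U\setminus\Delta$ is connected and dense in $U$, restriction gives injections
\begin{equation}\label{eq:inject}
\cI_p\hookrightarrow\cI_q\qquad(q\in U)
\end{equation}
that are compatible with the forms. For $q\notin\Delta$, this identifies $\cI_p$ with the subspace of $\cV_q$ fixed by the local monodromy. Its orthogonal $\cI_p^\perp\subset\cV_q$ is the space of \emph{vanishing cycles} at $p$.

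\begin{definition}
The \emph{abelian}, \emph{toric} and \emph{additive ranks} of $\cV$ at $p$ are
\[
a(p)=\tfrac12\dim(\cI_p/\rad\cI_p),\qquad t(p)=\dim\rad\cI_p,\qquad u(p)=g-a(p)-t(p).
\]
We set
\[
\mu(p)=2g-\dim\cI_p=t(p)+2u(p).
\]
The \emph{degeneracy loci} of $\cV$ are $D_k(\cV)=\{\mu\ge k\}$ and $A_i(\cV)=\{u\ge i\}$.
\end{definition}

The spaces $\cI_p$ and $\cI_p^\perp$ have the same radical, namely their intersection. Hence the form has rank $\mu(p)-t(p)=2u(p)$ on the vanishing cycles, in agreement with the definition in the introduction.

\begin{example}
For an elliptic surface with a section, the triple $(a,t,u)$ is $(1,0,0)$ at a smooth fibre, $(0,1,0)$ at a nodal fibre and $(0,0,1)$ at a cuspidal fibre. This accounts for the terminology.\qed
\end{example}

The toric rank is not semicontinuous, since a node may specialize to a cusp. The following lemma shows that the radical survives specialization unless the additive rank goes up.

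\begin{lemma}\label{lem:special}
If $q$ is sufficiently close to $p$, then $\mu(q)\le\mu(p)$ and $u(q)\le u(p)$. If moreover $u(q)=u(p)$, then $\rad\cI_q$ lies in the image of $\cI_p$ under \eqref{eq:inject}.
\end{lemma}

\begin{proof}
Choose $r\notin\Delta$ close to $q$, so that $\cI_p\subset\cI_q\subset\cV_r$. Then $\cI_q^\perp\subset\cI_p^\perp$. Comparing the dimensions of these two spaces, and the ranks of the form on them, gives the two inequalities.

Suppose that $u(q)=u(p)$, and let $N\subset\cI_q^\perp$ be a complement to the radical. Then $N$ is a non-degenerate subspace of $\cI_p^\perp$ of the largest possible dimension. It follows that $N^\perp\cap\cI_p^\perp$ is the radical of $\cI_p^\perp$. Therefore
\[
\rad\cI_q=N^\perp\cap\cI_q^\perp\subset N^\perp\cap\cI_p^\perp=\rad\cI_p\subset\cI_p.\qedhere
\]
\end{proof}

\begin{corollary}
The loci $D_k(\cV)$ and $A_i(\cV)$ are Zariski closed.
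\end{corollary}

\begin{proof}
They are constructible, because $\cI$ and its pairing are locally constant on the strata of an algebraic stratification. By Lemma~\ref{lem:special}, they are closed in the classical topology.
\end{proof}

For an irreducible closed subvariety $Y\subset\PP^n$, we write $\mu(Y)$, $t(Y)$ and $u(Y)$ for the values at a general point of $Y$.

\section{A vanishing theorem and its consequences}
\label{sec:vanishing}

We keep the notation of Section~\ref{sec:loci}, and assume from now on that
\begin{equation}\label{eq:noinv}
H^0(\PP^n\setminus\Delta,\cV)=0.
\end{equation}

\subsection{Local systems along complete curves}

Note that the curve in the following statement may be contained in $\Delta$.

\begin{theorem}\label{thm:vanishing}
Let $C$ be a smooth connected projective curve and let $c:C\to\PP^n$ be a non-constant morphism. Then every locally constant subsheaf $\cW\subset c^{-1}\cI$ is zero.
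\end{theorem}

\begin{proof}
Let $G=\mathrm{PGL}_{n+1}(\CC)$, and consider the map
\[
e:G\times C\to\PP^n,\qquad e(\gamma,x)=\gamma\cdot c(x).
\]
Write $\mathrm{pr}$ for the projection from $G\times C$ to $C$.

We first show that $\cW$ survives small translations of the curve. The inclusion of $\cW$ is a section of $\mathrm{pr}^{-1}\cW^\vee\otimes e^{-1}\cI$ over the compact set $\{1\}\times C$. It therefore extends to a morphism
\[
\varphi:\mathrm{pr}^{-1}\cW\to e^{-1}\cI
\]
over $\Omega\times C$, for some neighbourhood $\Omega$ of the identity in $G$. Near a point $(1,x)$, the map $\varphi$ sends a flat basis of $\cW$ to the pullbacks of linearly independent elements of $\cI_{c(x)}$. By \eqref{eq:inject}, these remain independent in all nearby stalks. Since $C$ is compact, we may shrink $\Omega$ so that $\varphi$ is injective. Thus $\cW$ embeds in $(\gamma c)^{-1}\cI$ for every $\gamma\in\Omega$.

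By Kleiman's transversality theorem~\cite{Kleiman}, there is a dense Zariski open set $G^\circ\subset G$ with the following property. For $\gamma\in G^\circ$, the map $\gamma c$ meets $\Delta$ only at points where $\Delta$ is a smooth hypersurface, and does so transversally. Fix $\gamma\in\Omega\cap G^\circ$, and put $C^\circ=C\setminus(\gamma c)^{-1}(\Delta)$. Let $H$ be the image of $\pi_1(C^\circ)$ in
\[
\Gamma=\pi_1(\PP^n\setminus\Delta).
\]
The curve $\gamma c(C)$ meets every hypersurface. Hence the loops around the punctures of $C^\circ$ include a meridian of each hypersurface component of $\Delta$. As $\PP^n$ is simply connected, these loops generate $\Gamma$ as a normal subgroup.

We claim that $H=\Gamma$. By the previous paragraph, it is enough to show that $H$ is normal. The set $e^{-1}(\Delta)$ is finite and \'etale over $G^\circ$, so
\[
E=(G^\circ\times C)\setminus e^{-1}(\Delta)
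\]
is a topological fibre bundle over $G^\circ$ with fibre $C^\circ$. The image of $\pi_1(C^\circ)$ in $\pi_1(E)$ is therefore normal. Now consider the maps
\[
\pi_1(E)\longrightarrow\pi_1\bigl(e^{-1}(\PP^n\setminus\Delta)\bigr)\longrightarrow\Gamma.
\]
The first is surjective, because $E$ is a dense Zariski open subset of a connected manifold. The map $e$ is a fibre bundle, being $G$-equivariant with homogeneous target. Its fibres are bundles over $C$ whose own fibres are cosets of a parabolic subgroup, so they are connected. Hence the second map is also surjective, and the claim follows.

Take a base point $x\in C^\circ$. The subspace $\cW_x\subset\cV_{\gamma c(x)}$ is stable under $H=\Gamma$. Since $\cW$ is locally constant on all of $C$, the loops around the punctures act trivially on $\cW_x$. The kernel of the action of $\Gamma$ on $\cW_x$ is a normal subgroup containing these loops, so it is all of $\Gamma$. By \eqref{eq:noinv}, we conclude that $\cW_x=0$.
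\end{proof}

\subsection{Boundaries of strata}

\begin{proposition}\label{prop:purity}
Let $Y\subset\PP^n$ be an irreducible closed subvariety of positive dimension.
\begin{enumerate}
\item If $\mu(Y)<2g$, there is an irreducible subvariety $Y'\subset Y$ of codimension one with $\mu(Y')>\mu(Y)$.
\item If $t(Y)>0$, there is an irreducible subvariety $Y'\subset Y$ of codimension one with $u(Y')>u(Y)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $Y^\circ\subset Y$ be a dense Zariski open set on which $\cI$ is locally constant. Let $Z\subset Y$ be the closed set where $\mu>\mu(Y)$ in the first case, and where $u>u(Y)$ in the second. Suppose that $Z$ is empty or has codimension at least two in $Y$. A general linear section of $Y$ of dimension one then misses $Z$ and meets $Y^\circ$. Normalizing a component that meets $Y^\circ$, we obtain a non-constant map $c:C\to Y\setminus Z$ from a smooth connected projective curve.

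In the first case, all stalks of $c^{-1}\cI$ have the same positive dimension. The injections \eqref{eq:inject} are then isomorphisms along $C$, so $c^{-1}\cI$ is locally constant. This contradicts Theorem~\ref{thm:vanishing}.

In the second case, $u$ is constant along $C$. Over $c^{-1}(Y^\circ)$, the radicals of the stalks form a locally constant subsheaf $\cW\subset c^{-1}\cI$ of rank $t(Y)>0$. Let $x$ be one of the finitely many remaining points of $C$, and let $B$ be a small disc around it. By \eqref{eq:inject}, the constant sheaf with stalk $\cI_{c(x)}$ is a subsheaf of $c^{-1}\cI|_B$. By Lemma~\ref{lem:special}, this subsheaf contains $\cW$ over $B\setminus\{x\}$. A local subsystem of a constant sheaf on a connected space is constant, so $\cW$ extends across $x$ as a locally constant subsheaf of $c^{-1}\cI$. Doing this at every such $x$, we again contradict Theorem~\ref{thm:vanishing}.
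\end{proof}

\begin{corollary}\label{cor:descent}
Let $Y\subset\PP^n$ be an irreducible closed subvariety.
\begin{enumerate}
\item If $k\le\min(\dim Y,2g)$, then $D_k(\cV)$ contains an irreducible subvariety of $Y$ of codimension at most $k$.
\item If $2i\le\min(\dim Y,2g)$, then $A_i(\cV)$ contains an irreducible subvariety of $Y$ of codimension at most $2i$.
\end{enumerate}
\end{corollary}

\begin{proof}
Both statements hold when the index is zero, and we argue by induction.

For the first, let $Y_1\subset Y\cap D_{k-1}(\cV)$ be irreducible of codimension at most $k-1$ in $Y$, so that $\dim Y_1\ge1$. If $\mu(Y_1)\ge k$, we are done. Otherwise $\mu(Y_1)=k-1<2g$, and part 1 of Proposition~\ref{prop:purity} applies.

For the second, let $Y_1\subset Y\cap A_{i-1}(\cV)$ be irreducible of codimension at most $2i-2$ in $Y$, so that $\dim Y_1\ge2$. We may assume that $u(Y_1)=i-1$. If $t(Y_1)>0$, then part 2 of the proposition gives the required subvariety. If $t(Y_1)=0$, then $\mu(Y_1)=2i-2<2g$, and part 1 gives a subvariety $Y_2\subset Y_1$ of codimension one with
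\[
t(Y_2)+2u(Y_2)>2i-2.
\]
Either $u(Y_2)\ge i$, or else $u(Y_2)=i-1$ and $t(Y_2)>0$. In the latter case we apply part 2 to $Y_2$, which still has positive dimension.
\end{proof}

\section{Degeneracy loci and singular fibres}
\label{sec:lagrangian}

We now return to a Lagrangian fibration $f$. By Lemma~\ref{lem:invariants}, the local system $\cV_f$ satisfies \eqref{eq:noinv}, and $D_k(f)=D_k(\cV_f)$. By definition, $A_i(f)=A_i(\cV_f)$.

\begin{theorem}\label{thm:betti}
Let $f:X\to\PP^n$ be a Lagrangian fibration, and let $Y\subset\PP^n$ be an irreducible closed subvariety.
\begin{enumerate}
\item If $k\le\dim Y$, then $D_k(f)\cap Y$ is non-empty and has a component of codimension at most $k$ in $Y$.
\item If $2i\le\dim Y$, then $A_i(f)\cap Y$ is non-empty and has a component of codimension at most $2i$ in $Y$.
\end{enumerate}
\end{theorem}

\begin{proof}
Apply Corollary~\ref{cor:descent} to $\cV_f$. Here $g=n$, so $\dim Y\le 2g$.
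\end{proof}

\begin{corollary}
Every Lagrangian fibration over $\PP^n$ has a fibre with $b_1\le n$, and a fibre of additive rank at least $\lfloor n/2\rfloor$.
\end{corollary}

\begin{theorem}\label{thm:rank}
Let $f:X\to\PP^n$ be a Lagrangian fibration. If $1\le 2i-1\le n$, then $S_i(f)$ is non-empty and its image in $\PP^n$ has dimension at least $n-2i+1$. In particular, there is a point of $X$ where $df$ has rank at most $\lfloor n/2\rfloor$.
\end{theorem}

\begin{proof}
Let $p\in D_{2i-1}(f)$. By Lemma~\ref{lem:orbit}, there is a point $x\in X_p$ with
\[
2\rank df_x\le 2n-2i+1,
\]
and hence $\rank df_x\le n-i$. So $f(S_i(f))$ contains $D_{2i-1}(f)$, which is non-empty of dimension at least $n-2i+1$ by Theorem~\ref{thm:betti}. For the last statement, take $i=\lceil n/2\rceil$.
\end{proof}

\begin{remark}\label{rem:general}
The symplectic form is essential only in passing from $D_k(f)$ to $S_i(f)$. Lemma~\ref{lem:invariants} holds, with the same proof, for any surjective morphism $X\to\PP^n$ with connected fibres, where $X$ is smooth and projective with $b_1(X)=0$. Corollary~\ref{cor:descent} therefore applies to every such morphism, with $g$ the irregularity of a general fibre.\qed
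\end{remark}

\section{Compactified Jacobians of genus two}
\label{sec:example}

Let $S\to\PP^2$ be the double cover branched along a very general sextic. It is a K3 surface, and the preimages of lines form a family of integral curves $C_p$ of arithmetic genus two, parametrized by the dual plane. Their compactified Jacobians are the fibres of a Lagrangian fibration $f:X\to\PP^2$; see~\cite{Beauville}. The discriminant is the dual of the sextic. By the Pl\"ucker formulae, it has degree $30$, with $324$ nodes and $72$ cusps.

The local system $\cV_f$ is the first cohomology of the smooth curves in the family. The universal curve is a $\PP^1$-bundle over $S$, so Remark~\ref{rem:general} gives $\cI_p\cong H^1(C_p)$. We obtain the following values.
\[
\begin{array}{l|l|ccc|c}
\text{point } p & \text{curve } C_p & a & t & u & b_1(X_p)\\ \hline
\text{outside }\Delta & \text{smooth} & 2&0&0&4\\
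\text{smooth point of }\Delta & \text{one node} & 1&1&0&3\\
\text{node of }\Delta & \text{two nodes} & 0&2&0&2\\
\text{cusp of }\Delta & \text{one cusp} & 1&0&1&2
\end{array}
\]
Thus $D_1(f)$ is a curve, $D_2(f)$ consists of $396$ points, $A_1(f)$ consists of $72$ points, and $D_3(f)$ and $A_2(f)$ are empty. For $n=2$, neither the codimensions nor the ranges of indices in Theorem~\ref{thm:betti} can be improved.

The example also shows the limit of our argument. The points where $df$ vanishes lie over the nodes of $\Delta$. However, the cusps alone satisfy both conclusions of Proposition~\ref{prop:purity} for $Y=\Delta$, so the proposition does not force the nodes to exist. We therefore leave the following question open.

\begin{question}
Does every Lagrangian fibration $f:X\to\PP^n$ have a point where $df=0$?
\end{question}

\begin{remark}
The answer is yes when the topological Euler characteristic of $X$ is non-zero, by a familiar argument. Suppose that $df$ is nowhere zero, and let $K$ be the maximal compact torus of $G_p$. Every closed orbit of $G_p$ is then an abelian variety of positive dimension, on which $K$ acts transitively. If the fixed locus of $K$ were non-empty, it would contain such an orbit, so it is empty. Hence every fibre has Euler characteristic zero, and so does $X$.\qed
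\end{remark}

\begin{thebibliography}{99}

\bibitem{AF} D.~Arinkin and R.~Fedorov, \emph{Partial Fourier--Mukai transform for integrable systems with applications to Hitchin fibration}, Duke Math. J. \textbf{165} (2016), 2991--3042.

\bibitem{Beauville} A.~Beauville, \emph{Counting rational curves on K3 surfaces}, Duke Math. J. \textbf{97} (1999), 99--108.

\bibitem{BBD} A.~Beilinson, J.~Bernstein and P.~Deligne, \emph{Faisceaux pervers}, Ast\'erisque \textbf{100} (1982).

\bibitem{Deligne} P.~Deligne, \emph{Th\'eorie de Hodge II}, Publ. Math. IH\'ES \textbf{40} (1971), 5--57.

\bibitem{FL} W.~Fulton and R.~Lazarsfeld, \emph{Connectivity and its applications in algebraic geometry}, Lecture Notes in Math. \textbf{862}, Springer, 1981, 26--92.

\bibitem{GP} M.~Gualtieri and B.~Pym, \emph{Poisson modules and degeneracy loci}, Proc. Lond. Math. Soc. \textbf{107} (2013), 627--654.

\bibitem{Hwang} J.-M.~Hwang, \emph{Base manifolds for fibrations of projective irreducible symplectic manifolds}, Invent. Math. \textbf{174} (2008), 625--644.

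\bibitem{HO} J.-M.~Hwang and K.~Oguiso, \emph{Characteristic foliation on the discriminant hypersurface of a holomorphic Lagrangian fibration}, Amer. J. Math. \textbf{131} (2009), 981--1007.

\bibitem{Kleiman} S.~Kleiman, \emph{The transversality of a general translate}, Compositio Math. \textbf{28} (1974), 287--297.

\bibitem{Mats} D.~Matsushita, \emph{On fibre space structures of a projective irreducible symplectic manifold}, Topology \textbf{38} (1999), 79--83; addendum, \textbf{40} (2001), 431--432.

\bibitem{Ngo} B.~C.~Ng\^o, \emph{Le lemme fondamental pour les alg\`ebres de Lie}, Publ. Math. IH\'ES \textbf{111} (2010), 1--169.

\bibitem{Nori} M.~V.~Nori, \emph{Zariski's conjecture and related problems}, Ann. Sci. \'Ecole Norm. Sup. \textbf{16} (1983), 305--344.

\bibitem{Pol} A.~Polishchuk, \emph{Algebraic geometry of Poisson brackets}, J. Math. Sci. \textbf{84} (1997), 1413--1444.

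\bibitem{Sawon} J.~Sawon, \emph{On the discriminant locus of a Lagrangian fibration}, Math. Ann. \textbf{341} (2008), 201--221.

\end{thebibliography}

\end{document}
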